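\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage[breaklinks]{hyperref}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\TC}{\mathsf{TC}}
\newcommand{\m}{\mathsf m}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{A spectral gap is the only obstruction to low-dimensional embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an $n$-point metric space $(\cM,d)$ and $D>1$, let $\sigma_D(\cM)$ be the infimal $L_2$ norm of a linear operator that reproduces the normalized differences $(\delta_x-\delta_y)/d(x,y)$ to within transportation cost $1/D$. We prove that this intrinsic quantity determines the least dimension $\dim_D(\cM)$ of a normed space into which $\cM$ embeds with distortion $D$. Namely, for every $0<\e\le 1$,
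$$
\dim_D(\cM)\ge \frac{\e^2}{4D^2\sigma_{(1+\e)D}(\cM)^2}\qquad\text{and}\qquad \dim_{(1+\e)D}(\cM)\lesssim \frac{\log n}{\e^2\sigma_D(\cM)^2}.
$$
The first estimate contains Naor's theorem that expanders have no low-dimensional bi-Lipschitz embeddings. The second is a converse that holds for every finite metric space, and it comes with a polynomial time algorithm that finds an embedding of nearly optimal dimension. We also prove a dichotomy for Banach lattices and unitary ideals. Either the space contains expanders, or each of its $n$-point subsets of aspect ratio $\Delta$ embeds almost isometrically into a normed space of dimension $\Delta^{O(1)}\log n$. The latter holds, in particular, for the nuclear norm.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\cM,d)$ be a metric space with $n\ge 2$ points. For $D\ge 1$, write $\dim_D(\cM)$ for the least dimension of a real normed space $X$ that admits a map $f:\cM\to X$ with $d(x,y)\le \|f(x)-f(y)\|\le Dd(x,y)$ for all $x,y\in \cM$. Let $\cP$ be the set of ordered pairs of distinct points of $\cM$. For a scalar or vector-valued function $h$ on $\cM$, put
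$$
\forall\, p=(x,y)\in \cP,\qquad \nabla h(p)=\frac{h(x)-h(y)}{d(x,y)}\qquad\text{and}\qquad \m(p)=\frac{\delta_x-\delta_y}{d(x,y)}.
$$
The {\em molecules} $\m(p)$ are unit vectors in the space $\TC(\cM)$ of signed measures of total mass zero on $\cM$. The norm of this space is the transportation cost, which by Kantorovich duality is $\|v\|_\TC=\max\{\langle h,v\rangle:\ h:\cM\to \R\text{ is $1$-Lipschitz}\}$.

Given $D>1$, a {\em $D$-certificate} for $\cM$ consists of two probability measures $\mu,\nu$ on $\cP$ and a real matrix $T=(T_{pe})$, indexed by $\supp(\mu)\times \supp(\nu)$, such that
\begin{equation}\label{eq:certificate}
\forall\, p\in \supp(\mu),\qquad \Big\|\m(p)-\sum_{e\in \supp(\nu)}T_{pe}\m(e)\Big\|_\TC\le \frac1D.
\end{equation}
Let $\sigma_D(\cM)$ be the infimum of $\|T\|_{L_2(\nu)\to L_2(\mu)}$ over all $D$-certificates. Thus $\sigma_D(\cM)$ is small when some operator strongly contracts every real-valued function and yet nearly fixes the function $\m$. This is the sense in which we speak of a spectral gap. The entries of $T$ may have either sign. Our main result is as follows.

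\begin{theorem}\label{thm:main}
For every $n$-point metric space $\cM$, every $D>1$ and every $0<\e\le 1$,
\begin{equation}\label{eq:main}
\dim_D(\cM)\ge \frac{\e^2}{4D^2\sigma_{(1+\e)D}(\cM)^2}\qquad\text{and}\qquad \dim_{(1+\e)D}(\cM)\lesssim \frac{\log n}{\e^2\sigma_D(\cM)^2}.
\end{equation}
\end{theorem}

Here and below, $\lesssim$, $\gtrsim$ and $\asymp$ hide universal constant factors.

The model certificate is a random walk on an expander. Let $\cM$ be a connected $k$-regular graph with its path metric, let $A$ be its normalized adjacency matrix, and write $\eta=1-\lambda_2(A)$ and $B=(I+A)/2$. At least half of the $n^2$ pairs of vertices are at distance at least $r$, for some $r\asymp \log_k n$. Let $\mu$ be uniform on those pairs and let $\nu$ be uniform on the directed edges. For $g\in L_2(\nu)$, let $F$ be the mean-zero function for which $\nabla F$ is the orthogonal projection of $g$ onto the gradients. Then $2\eta\|F\|_2^2\le \|g\|_{L_2(\nu)}^2$, where $\|\cdot\|_2$ refers to the uniform probability measure on $\cM$. Put $Tg=\nabla B^tF$ with $t=\lfloor r/(4D)\rfloor$. A $1$-Lipschitz function $h$ satisfies $|h-B^th|\le t$, so this is a $2D$-certificate. Also, $\|Tg\|_{L_2(\mu)}^2\le 4\|B^tF\|_2^2/r^2$, so $\|T\|^2\le 2e^{-\eta t}/(\eta r^2)$. The first estimate of~\eqref{eq:main} therefore gives
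$$
\dim_D(\cM)\ge \frac{\eta r^2}{8D^2}e^{\eta\lfloor r/(4D)\rfloor}.
$$
When $k\lesssim 1$ and $\eta\gtrsim 1$ we recover the bound $\dim_D(\cM)\gtrsim n^{c/D}$ of Naor~\cite{Nao17}.

The substance of Theorem~\ref{thm:main} is its second estimate. It says that whenever a finite metric space requires a dimension much larger than $D^2\log n$, for whatever reason, there is a proof of the kind that we just saw. The proof also has an algorithmic consequence.

\begin{corollary}\label{cor:algorithm}
There is a randomized algorithm with the following property. Given an $n$-point metric space $\cM$ with rational distances, $D\ge 1$ and $0<\e\le 1$, it runs in time polynomial in the input size and $1/\e$, and with high probability outputs a norm on $\R^k$ together with an embedding of $\cM$ into it of distortion at most $(1+\e)D$, where
$$
k\lesssim \frac{D^2\log n}{\e^2}\dim_D(\cM).
$$
The norm is presented as the maximum of the absolute values of at most $n^2$ linear functionals.
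\end{corollary}

For the classical Banach spaces, one can ask whether ordinary expanders already account for every failure of dimension reduction. We show that they do, for subsets that span a limited range of scales. The {\em aspect ratio} of a finite metric space is its diameter divided by its least positive distance. For a symmetric Banach sequence space $E$, the {\em unitary ideal} $\mathsf S_E$ consists of the compact operators on Hilbert space whose singular values belong to $E$, normed by the $E$-norm of those values. The choice $E=\ell_1$ gives the nuclear norm.

\begin{theorem}\label{thm:classical}
Let $X$ be a Banach lattice of finite cotype, or let $X=\mathsf S_E$ where $E$ has finite cotype. For every $\e>0$ there is $C=C(X,\e)$ such that for all $\Delta\ge 2$, every $n$-point set $\cM\subseteq X$ of aspect ratio at most $\Delta$ satisfies
\begin{equation}\label{eq:classical}
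\dim_{1+\e}(\cM)\le \Delta^{C}\log n.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:dichotomy}
Let $X$ be a Banach lattice or a unitary ideal. Exactly one of the following holds.
\begin{enumerate}
\item Some sequence of bounded degree expanders embeds into $X$ with bounded distortion.
\item For every $\e>0$ there is $C$ such that~\eqref{eq:classical} holds for all finite subsets of $X$.
\end{enumerate}
\end{corollary}

Indeed, a space without finite cotype contains the spaces $\ell_\infty^n$ uniformly~\cite{MP76}, hence it contains all finite metric spaces and (1) holds. If $X$ has finite cotype, then (2) follows from Theorem~\ref{thm:classical}; note that $E$ is a subspace of $\mathsf S_E$. The two alternatives are incompatible because a bi-Lipschitz copy of an $n$-vertex expander has aspect ratio $O(\log n)$ and requires dimension $n^{\Omega(1)}$. So, for subsets of these spaces of polylogarithmic aspect ratio, the worst-case dimension is either polylogarithmic or polynomial in $n$.

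\subsection{Dimensionality reduction}
Johnson and Lindenstrauss~\cite{JL84} asked how large $\dim_D(\cM)$ can be. After lower bounds by Bourgain~\cite{Bou85} and by Linial, London and Rabinovich~\cite{LLR95}, the worst case was found to be $n^{\Theta(1/D)}$ by Johnson, Lindenstrauss and Schechtman~\cite{JLS87} and Matou\v{s}ek~\cite{Mat96}. Matou\v{s}ek's lower bound is a counting argument based on real algebraic geometry. Naor~\cite{Nao17,Nao21} found an analytic argument that applies to every expander, even for average distortion.

These results concern extremal examples, and they do not say how to recognize the low-dimensional metric spaces. For Hilbert space targets, an intrinsic criterion and an algorithm were obtained in~\cite{LLR95} by semidefinite duality. The wish for a comparable method for low-dimensional normed spaces is discussed in~\cite[Section~1.1]{Nao18}, in connection with the bi-Lipschitz embedding problem into $\R^k$. The apparent difficulty is that dimension is a rank constraint and that the norm is itself unknown. Theorem~\ref{thm:main} and Corollary~\ref{cor:algorithm} supply such a criterion and such an algorithm, up to a factor $O(D^2\log n)$ in the dimension for fixed $\e$. In particular, the lower bounds that counting arguments produce always have analytic certificates. For Euclidean targets of fixed dimension the algorithmic situation is very different~\cite{MS10}.

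The closest precedent for our argument comes from communication complexity. Lee and Shraibman~\cite{LS09} used John's theorem and random projection to show that the approximate rank of a sign matrix is governed by its approximate $\gamma_2$ norm; see also~\cite{LMSS07}. Lemma~\ref{lem:gamma} below adapts this idea to matrices whose rows are gradients. What we add is the observation that the adaptation loses almost nothing in the distortion, and the identification of the dual objects with~\eqref{eq:certificate}. In the linear theory, Pisier~\cite{Pis10} characterized subspaces of quotients of $\theta$-Hilbertian spaces by testing them against operators of small $L_2$ norm. Theorem~\ref{thm:main} is similar in spirit.

For $X=\ell_1$, Theorem~\ref{thm:classical} follows by sampling cuts, and Bartal and Gottlieb~\cite{BG16} treat bounded ranges of distances in $\ell_p$ for $1\le p\le 2$. Eskenazis~\cite{Esk21} obtains additive guarantees for incompressible subsets of $\ell_p$. We know of no earlier result of this kind for general lattices or for matrix norms. If the aspect ratio is unrestricted and the target must be a subspace of $X$, then $\ell_1$ and the nuclear norm require polynomial dimension~\cite{BC05,NPS17}, while dimension $n^{o(1)}$ suffices in $\ell_p$ for $1<p<\infty$~\cite{OAI26}. See~\cite{NR26} for a superlogarithmic lower bound for $\ell_p^k$ targets when $p>2$.

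\begin{remark}\label{rem:log}
The factor $\log n$ in~\eqref{eq:main} cannot be removed. If $\cM$ is a subset of a Hilbert space, then the argument of Section~\ref{sec:lower} gives $\sigma_D(\cM)\ge 1-1/D$. On the other hand, the equilateral space has $\dim_D(\cM)\ge (\log n)/\log(2D+1)$ by a comparison of volumes.
\end{remark}

\subsection{Roadmap}
Section~\ref{sec:main} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:algorithm}. Section~\ref{sec:classical} proves Theorem~\ref{thm:classical}. Section~\ref{sec:discussion} describes what our results leave unresolved.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Overview}
An embedding into a normed space provides, for each pair $p\in \cP$, a Lipschitz function $h_p$ that separates $p$, and the dimension bounds the rank of the matrix $(\nabla h_p(e))_{p,e\in \cP}$. If we forget the rank, then the admissible matrices form a convex set. We minimize the $\gamma_2$ norm over this set. A random projection converts a matrix of small $\gamma_2$ norm into a nearby matrix of small rank. Since the projection is linear, the rows of the new matrix are still gradients, so it describes an embedding.

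If instead the minimum is large, then we obtain a separating functional. The admissible matrices are constrained one row at a time, so each row of this functional can be analyzed by linear programming duality. This yields~\eqref{eq:certificate}.

\subsection{The lower bound}\label{sec:lower}
Let $f:\cM\to X$ be an embedding as in the definition of $k=\dim_D(\cM)$, and let $(\mu,\nu,T)$ be a $(1+\e)D$-certificate. The linear map $\TC(\cM)\to X$ that sends $\delta_x-\delta_y$ to $f(x)-f(y)$ has norm at most $D$. Applying it to~\eqref{eq:certificate}, we get
$$
\forall\, p\in \supp(\mu),\qquad \Big\|\sum_e T_{pe}\nabla f(e)\Big\|\ge \|\nabla f(p)\|-\frac{1}{1+\e}\ge \frac\e2.
$$
By John's theorem~\cite{Joh48} there is a Euclidean norm on $X$ with $|\cdot|\le \|\cdot\|\le \sqrt k\,|\cdot|$. The norm of $T$ on Euclidean-valued functions equals its norm on real-valued functions, and $|\nabla f|\le D$. Hence $\e/2\le \sqrt k D\|T\|_{L_2(\nu)\to L_2(\mu)}$. This is the first estimate of~\eqref{eq:main}.

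\subsection{A convex relaxation}
For a real matrix $G$, let $\gamma_2(G)$ be the least $\gamma\ge 0$ such that $G_{pe}=\langle w_p,v_e\rangle$ for some vectors in a Hilbert space with $|w_p|\le \gamma$ and $|v_e|\le 1$. This is a norm. For $D\ge 1$, let $\cK_D$ be the set of all matrices $(\nabla h_p(e))_{p,e\in \cP}$ in which each $h_p:\cM\to \R$ is $D$-Lipschitz and satisfies $\nabla h_p(p)\ge 1$. The set $\cK_D$ is compact and convex. It is nonempty, because we may take $h_{(x,y)}=d(\cdot,y)$. Put
$$
\Gamma_D(\cM)=\min_{G\in \cK_D}\gamma_2(G)\ge 1.
$$

\begin{lemma}\label{lem:gamma}
For every $D\ge 1$ and $0<\e\le 1$,
$$
\Gamma_D(\cM)^2\le D^2\dim_D(\cM)\qquad\text{and}\qquad \dim_{(1+\e)D}(\cM)\lesssim \frac{\Gamma_D(\cM)^2\log n}{\e^2}.
$$
\end{lemma}

\begin{proof}
Take $f,k,|\cdot|$ as in Section~\ref{sec:lower}. Let $x_p^*\in X^*$ be a unit functional that norms $\nabla f(p)$. The functions $h_p=x_p^*\circ f$ define an element of $\cK_D$. The Euclidean norms of $x_p^*$ and $\nabla f(e)$ are at most $\sqrt k$ and $D$, respectively. This proves the first assertion.

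Conversely, write $\Gamma=\Gamma_D(\cM)$ and factor a minimizer as $\nabla h_p(e)=\langle w_p,v_e\rangle$, with $|w_p|\le \Gamma$ and $|v_e|\le 1$. After an orthogonal projection we may assume that all the $v_e$ lie in the span $H$ of the $w_p$. Fix $o\in \cM$ and define $u:\cM\to H$ by $u(o)=0$ and $u(x)=d(x,o)v_{(x,o)}$ for $x\ne o$. Then $\langle w_p,u(x)\rangle=h_p(x)-h_p(o)$, so $\langle w_p,\nabla u(e)\rangle=\langle w_p,v_e\rangle$ for all $p$. Consequently $v_e=\nabla u(e)$.

Apply the Johnson--Lindenstrauss lemma~\cite{JL84} to the $O(n^4)$ vectors $w_p/\Gamma\pm v_e$. It gives a linear map $L:H\to \R^k$, with $k\lesssim \e^{-2}\Gamma^2\log n$, that preserves their squared lengths up to factors $1\pm \e/(3\Gamma)$. By polarization,
$$
\forall\, p,e\in \cP,\qquad \big|\langle Lw_p,Lv_e\rangle-\nabla h_p(e)\big|\le \frac\e3.
$$
Define $\|z\|=\max_{p}|\langle Lw_p,z\rangle|$ on $\R^k$, and divide by the kernel of this seminorm if necessary. The map $f=L\circ u$ has $\nabla f(e)=Lv_e$. Hence $1-\e/3\le \|\nabla f(e)\|\le D+\e/3$ for every $e\in \cP$, where the lower bound comes from $p=e$. The ratio of these bounds is at most $(1+\e)D$.
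\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:algorithm}]
The above proof shows that $\Gamma_D(\cM)^2$ is the minimum of $\max_p|w_p|^2$ subject to
$$
\forall\, p,e\in \cP,\qquad |\nabla u(e)|^2\le 1,\qquad |\langle w_p,\nabla u(e)\rangle|\le D,\qquad \langle w_p,\nabla u(p)\rangle\ge 1.
$$
This is a semidefinite program of polynomial size in the Gram matrix of the vectors $w_p$ and $u(x)$. We may require $u(o)=0$. The optimum is at most $n$, by the isometric embedding of $\cM$ into $\ell_\infty^n$. So, we may restrict to a bounded feasible region and solve the program in polynomial time with errors that are negligible compared with $\e$. Then take $L$ to be a random projection, and use Lemma~\ref{lem:gamma} with $\e/2$ in place of $\e$.
\end{proof}

\subsection{Duality}
Let $\gamma_2^*(S)=\max\{\sum_{p,e}S_{pe}G_{pe}:\ \gamma_2(G)\le 1\}$ be the dual norm. We need the following classical factorization, which goes back to Grothendieck. If $\gamma_2^*(S)<1$, then there are probability measures $\mu,\nu$ of full support such that
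\begin{equation}\label{eq:factor}
\forall\, g:\cP\to \R,\qquad \sum_p\frac{1}{\mu(p)}\Big(\sum_e S_{pe}g(e)\Big)^2\le \sum_e\nu(e)g(e)^2.
\end{equation}
To recall why, the dual of the semidefinite program that defines $\gamma_2^*(S)$ provides $a_p,b_e>0$ with $\sum a_p+\sum b_e<1$ such that $\sum S_{pe}f(p)g(e)\le \sum a_pf(p)^2+\sum b_eg(e)^2$ for all $f,g$. Let $\mu,\nu$ be proportional to $a,b$. Replacing $(f,g)$ by $(tf,g/t)$ and optimizing over $t>0$ gives $\sum S_{pe}f(p)g(e)\le \|f\|_{L_2(\mu)}\|g\|_{L_2(\nu)}$, which is~\eqref{eq:factor}.

In view of Lemma~\ref{lem:gamma}, the next lemma completes the proof of Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:dual}
For every $D>1$ we have $\sigma_D(\cM)\le 2/\Gamma_D(\cM)$.
\end{lemma}

\begin{proof}
Fix $0<\gamma<\Gamma_D(\cM)$. The compact convex sets $\cK_D$ and $\{G:\gamma_2(G)\le \gamma\}$ are disjoint. So, there is a matrix $S$ with
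\begin{equation}\label{eq:separate}
\gamma_2^*(S)<1\qquad\text{and}\qquad \min_{G\in \cK_D}\sum_{p,e}S_{pe}G_{pe}>\gamma.
\end{equation}
Write $s_p=\sum_eS_{pe}\m(e)\in \TC(\cM)$. The rows of $G\in \cK_D$ can be chosen independently, so the minimum in~\eqref{eq:separate} equals $\sum_p\rho_p$, where
$$
\rho_p=\min\big\{\langle h,s_p\rangle:\ h\text{ is $D$-Lipschitz},\ \langle h,\m(p)\rangle\ge 1\big\}
=\max_{\lambda\ge 0}\big(\lambda-D\|s_p-\lambda \m(p)\|_\TC\big).
$$
The last equality is linear programming duality. Let $\lambda_p$ be a maximizer if $\rho_p>0$, and put $\lambda_p=0$ otherwise. Then $\lambda_p\ge \rho_p$ for every $p$, and so
\begin{equation}\label{eq:lambda}
\sum_p\lambda_p>\gamma,\qquad\text{and}\qquad \Big\|\frac{s_p}{\lambda_p}-\m(p)\Big\|_\TC<\frac1D\quad\text{whenever }\lambda_p>0.
\end{equation}

Choose $\mu,\nu$ as in~\eqref{eq:factor}, and for $t>0$ put $U_t=\{p:\lambda_p\ge t\mu(p)\}$. There is $t>0$ with $t^2\mu(U_t)>\gamma^2/4$, because otherwise
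$$
\sum_p\lambda_p=\int_0^\infty\mu(U_t)\,dt\le \int_0^\infty\min\Big\{1,\frac{\gamma^2}{4t^2}\Big\}\,dt=\gamma.
$$
Let $\mu'$ be $\mu$ conditioned on $U_t$, and put $T_{pe}=S_{pe}/\lambda_p$ for $p\in U_t$. By~\eqref{eq:lambda}, $(\mu',\nu,T)$ is a $D$-certificate. By~\eqref{eq:factor},
$$
\|Tg\|_{L_2(\mu')}^2=\frac{1}{\mu(U_t)}\sum_{p\in U_t}\frac{\mu(p)}{\lambda_p^2}\Big(\sum_eS_{pe}g(e)\Big)^2\le \frac{\|g\|_{L_2(\nu)}^2}{t^2\mu(U_t)}\le \frac{4}{\gamma^2}\|g\|_{L_2(\nu)}^2.
$$
Now let $\gamma\to \Gamma_D(\cM)$.
\end{proof}

\begin{remark}
At a logarithmic cost, the certificate can be made to resemble a random walk with signs. By~\cite{FRT04,Gup01} there is a random weighted tree with vertex set $\cM$ whose metric dominates $d$ and has expectation at most $\Lambda d$, where $\Lambda\lesssim \log n$. Routing along this tree and averaging gives a linear map $R:\TC(\cM)\to \ell_1(\cP)$ of norm at most $\Lambda$ such that $v=\sum_e(Rv)_e\m(e)$ for all $v$. The matrix $S'$ whose rows are $Rs_p$ defines the same vectors $s_p$ as $S$. It also satisfies $\gamma_2^*(S')<\Lambda$, since $|\sum_{e'}(R\m(e))_{e'}v_{e'}|\le \Lambda$ whenever all $|v_{e'}|\le 1$. Running the above proof with $S'/\Lambda$ gives a $D$-certificate of norm $O(\Lambda/\Gamma_D(\cM))$ in which $\sum_e|T_{pe}|\le 2\Lambda$ for every $p$.
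\end{remark}

\section{Dimension reduction in lattices and unitary ideals}\label{sec:classical}

Here we prove Theorem~\ref{thm:classical}. By Lemma~\ref{lem:gamma}, we need to separate each pair $a,b\in \cM$ by a nearly $1$-Lipschitz function that is an inner product of short vectors. We start from a functional that norms $a-b$ and modify it twice. First we let it see only those coefficients of its argument that are comparable in size to the coefficients of $a-b$. Then we discard the terms in which the functional is far from a density attached to the argument.

Sorting coefficients by size is a familiar device, used for symmetric norms in~\cite{ANNRW17}. The resulting map into Hilbert space is akin to the generalized Mazur maps of~\cite{OS94,Ric15}.

\subsection{Reduction to finite dimensions}
A Banach lattice of finite cotype is order continuous and $q$-concave for some $2\le q<\infty$; see~\cite[Sections~1.a and~1.f]{LT79}. The latter means that for some $K\ge 1$,
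\begin{equation}\label{eq:concave}
\Big(\sum_i\|x_i\|^q\Big)^{1/q}\le K\Big\|\Big(\sum_i|x_i|^q\Big)^{1/q}\Big\|
\end{equation}
for all finite sequences $(x_i)$. Finitely many vectors in an order continuous lattice can be approximated by vectors in the span of finitely many disjoint positive elements. Likewise, if $E$ has finite cotype, then finite matrices are dense in $\mathsf S_E$. We may therefore assume that $E$ is $\R^m$ with a lattice norm that satisfies~\eqref{eq:concave}, and that one of the following holds.
\begin{itemize}
\item {\em Lattice case.} $X=E$.
\item {\em Matrix case.} $E$ is symmetric, and $X$ is the space of $m\times m$ matrices with the norm of $\mathsf S_E$.
\end{itemize}
No estimate below depends on $m$. We give $X$ its standard real inner product, which in the matrix case is $\langle x,y\rangle=\operatorname{Re}\operatorname{tr}(x^*y)$.

Each $x\in X$ can be written as $x=\sum_{j=1}^m\lambda_j(x)\psi_j$, with $\lambda_j(x)\ge 0$ and $\psi_1,\ldots,\psi_m$ orthonormal. In the lattice case $\psi_j=\pm e_j$. In the matrix case this is a singular value decomposition, with $\lambda(x)$ nonincreasing. In both cases $\|x\|=\|\lambda(x)\|_E$. For an odd function $f$ and a set $I\subseteq (0,\infty)$, write
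$$
f(x)=\sum_jf(\lambda_j(x))\psi_j\qquad\text{and}\qquad x_I=\sum_{j:\ \lambda_j(x)\in I}\lambda_j(x)\psi_j.
$$

Normalize so that $0\in \cM$ and all nonzero distances in $\cM$ lie in $[1,\Delta]$. Fix $Q,R\ge 2$ and $N\in \N$, to be specified later. Also fix a shift $s\in \{0,\ldots,N-1\}$, over which we will eventually average. For $t>0$ and $l\in \Z$, put
$$
f_t(\lambda)=\frac{\lambda}{1+\lambda^2/t^2},\qquad t_l=Q^{2(Nl+s)},\qquad g_l=f_{t_{l+1}}-f_{t_l},\qquad W_s=\bigcup_{l\in \Z}\Big[\frac{t_l}{Q},Qt_l\Big).
$$
The sets $W_0,\ldots,W_{N-1}$ are disjoint. For $\lambda\ge 0$, the quantity $f_t(\lambda)$ increases from $0$ to $\lambda$ as $t$ grows, and it is at most $t/2$. Hence
\begin{equation}\label{eq:g}
\forall\,\lambda\ge 0,\qquad 0\le g_l(\lambda)\le Q^{2N}t_l\qquad\text{and}\qquad \sum_{l\in \Z}g_l(\lambda)=\lambda.
\end{equation}

Fix $p=(a,b)\in \cP$ and decompose $a-b=\sum_i\tau_i\varphi_i$ as above, so that $\tau=\lambda(a-b)$. Choose $\xi\in [0,\infty)^m$, supported where $\tau_i>0$, with $\|\xi\|_{E^*}=1$ and $\sum_i\xi_i\tau_i=\|a-b\|$. When $\xi_i>0$, let $l(i)$ be the integer $l$ for which $t_l\le \tau_i<t_{l+1}$. Define
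$$
\xi^l=\sum_{i:\ l(i)=l}\xi_i\varphi_i\qquad\text{and}\qquad H_{p,s}(x)=\sum_{l\in \Z}\langle \xi^l,g_l(x)\rangle.
$$

\subsection{Sorting coefficients is almost isometric}

\begin{lemma}\label{lem:bands}
Let $x,y\in X$ and $z=x-y$. Put $\Phi(z)=\sum_l\langle \xi^l,z_{[t_l,t_{l+1})}\rangle$. Then $|\Phi(z)|\le \|z\|$, we have $\Phi(a-b)=\|a-b\|$, and
\begin{equation}\label{eq:bands}
|H_{p,s}(x)-H_{p,s}(y)-\Phi(z)|\le 4\|z_{W_s}\|+\frac{38}{Q}\big(\|y\|+\|z\|\big).
\end{equation}
\end{lemma}

\begin{proof}
For $w\in X$ and $\alpha\in [0,\infty)^m$, we define a relation $w\prec \alpha$. In the lattice case it means that $|w|\le \alpha$ coordinatewise. In the matrix case it means that $\lambda(w)$ is weakly majorized by $\alpha$: for each $k$, the sum of the $k$ largest entries of $\lambda(w)$ is at most the corresponding sum for $\alpha$. We claim that
\begin{equation}\label{eq:principle}
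w_l\prec \alpha_l\ \text{ for all }l\in \Z\qquad\Longrightarrow\qquad \Big|\sum_l\langle \xi^l,w_l\rangle\Big|\le \Big\|\sum_l\alpha_l\Big\|_E.
\end{equation}
This is clear in the lattice case. In the matrix case, von Neumann's trace inequality and summation by parts bound $|\langle \xi^l,w_l\rangle|$ by the scalar product of the decreasing rearrangements of $(\xi_i)_{l(i)=l}$ and $\alpha_l$. The sum of these bounds is at most the scalar product of the decreasing rearrangements of $\xi$ and of the concatenation of all the $\alpha_l$. Any $k$ entries of the concatenation involve at most $k$ coordinates, so the concatenation is weakly majorized by $\sum_l\alpha_l$. Since $E$ is symmetric, \eqref{eq:principle} follows.

Taking $w_l=z_{[t_l,t_{l+1})}$ in~\eqref{eq:principle} gives $|\Phi(z)|\le \|z\|$. Also, $\Phi(a-b)=\sum_i\xi_i\tau_i=\|a-b\|$.

To prove~\eqref{eq:bands}, fix $t>0$ and put $y'=y+z_{(0,t/Q)}$ and $y''=y'+z_{[t/Q,Qt)}$. Then
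$$
f_t(x)-f_t(y)-z_{(0,t)}=w_t^1+w_t^2+w_t^3+w_t^4,
$$
where
\begin{align*}
w_t^1&=f_t(y')-f_t(y)-z_{(0,t/Q)},& w_t^2&=f_t(y'')-f_t(y'),\\
w_t^3&=-z_{[t/Q,t)},& w_t^4&=f_t(x)-f_t(y'').
\end{align*}
Write $\lambda=\lambda(z)$, $\rho=\lambda(y)+\lambda(z)$ and $\beta_t(r)=\min\{r,t/Q\}\min\{1,r/t\}$. With all operations on vectors performed coordinatewise, we will show that
\begin{equation}\label{eq:four}
w_t^1\prec 3\beta_t(\rho),\qquad w_t^2,w_t^3\prec \lambda\1_{\{t/Q\le \lambda<Qt\}},\qquad w_t^4\prec 2t\1_{\{\lambda\ge Qt\}}.
\end{equation}

The bound on $w_t^3$ is immediate. For the others we pass to self-adjoint matrices. In the lattice case, treat each coordinate as a $1\times 1$ matrix. In the matrix case, replace each $w$ by $\left(\begin{smallmatrix}0&w\\ w^*&0\end{smallmatrix}\right)$. This operation is real-linear, commutes with odd functions, and repeats each singular value twice, so it suffices to prove the doubled version of~\eqref{eq:four}.

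For a self-adjoint matrix $U$, the matrices $J_\pm(U)=\pm \mathrm{i}t(U\pm \mathrm{i}t)^{-1}$ are contractions. Since $f_t(\lambda)=\frac{t^2}{2}\sum_\pm(\lambda\pm \mathrm it)^{-1}$, the resolvent identity gives
\begin{equation}\label{eq:resolvent}
f_t(U)-f_t(V)=\frac12\sum_\pm J_\pm(U)(U-V)J_\pm(V).
\end{equation}
This proves the bound on $w_t^2$. It also shows that the rank of $f_t(U)-f_t(V)$ is at most twice that of $U-V$. The operator norm of $f_t(U)-f_t(V)$ is at most $t$, so the bound on $w_t^4$ follows.

For $w_t^1$, let $U,V$ correspond to $y',y$ and put $Z=U-V$. By~\eqref{eq:resolvent}, $f_t(U)-f_t(V)-Z$ is the average over $J\in\{J_+,J_-\}$ of
\begin{equation}\label{eq:three}
\big(J(U)-J(V)\big)ZJ(V)+\big(J(V)-I\big)ZJ(V)+Z\big(J(V)-I\big).
\end{equation}
The singular values of $Z$ are termwise at most $\min\{\rho,t/Q\}$. Moreover,
$$
J_\pm(V)-I=-V(V\pm \mathrm it)^{-1}\qquad\text{and}\qquad J_\pm(U)-J_\pm(V)=-J_\pm(U)Z(V\pm \mathrm it)^{-1},
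$$
so the singular values of both of these matrices are termwise at most $\min\{1,\rho/t\}$. By Horn's inequality, the singular values of a product are weakly majorized by the termwise product of the singular values of the factors; see~\cite{Bha97} for this and the other matrix inequalities used here. Each of the three terms of~\eqref{eq:three} is therefore weakly majorized by $\beta_t(\rho)$. This completes the proof of~\eqref{eq:four}.

Because $t_{l+1}\ge Q^2t_l$, for every $r>0$ we have
$$
\sum_l\beta_{t_l}(r)= \sum_{t_l\le r}\frac{t_l}{Q}+\sum_{r<t_l\le Qr}\frac rQ+\sum_{t_l>Qr}\frac{r^2}{t_l}\le \frac{5r}{Q}\qquad\text{and}\qquad \sum_{t_l\le r/Q}2t_l\le \frac{4r}{Q}.
$$
Four applications of~\eqref{eq:principle} now give
$$
\Big|\sum_l\big\langle \xi^l,f_{t_l}(x)-f_{t_l}(y)-z_{(0,t_l)}\big\rangle\Big|\le \frac{15\|\rho\|_E}{Q}+2\|z_{W_s}\|+\frac{4\|z\|}{Q}.
$$
The same bound holds when $t_l$ is replaced by $t_{l+1}$ and $\xi^l$ is left unchanged. Subtracting one sum from the other yields~\eqref{eq:bands}.
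\end{proof}

\subsection{Approximation by an inner product}

\begin{lemma}\label{lem:inner}
There are vectors $(A_{p,s})_{p\in \cP}$ and $(B_s(x))_{x\in \cM}$ in a Hilbert space, with $|A_{p,s}|^2\le R\Delta$ and $|B_s(x)|^2\le 3RQ^{2N}$, such that
\begin{equation}\label{eq:inner}
\forall\, p\in \cP,\ \forall\, x\in \cM,\qquad \big|H_{p,s}(x)-\langle A_{p,s},B_s(x)\rangle\big|\le \frac1R+2K\Delta\Big(\frac{\Delta}{R}\Big)^{1/q}.
\end{equation}
\end{lemma}

\begin{proof}
Write $x=\sum_j\lambda_j\psi_j$, so that $\|\lambda\|_E\le \Delta$. By~\eqref{eq:concave}, multiplication by $\lambda$ is an operator from $\ell_\infty^m$ to $E$ whose $q$-summing norm is at most $K\Delta$. By Pietsch's domination theorem~\cite[Chapter~2]{DJT95}, there is a probability measure $\omega_0$ on $\{1,\ldots,m\}$ such that $\|\lambda v\|_E\le K\Delta\|v\|_{L_q(\omega_0)}$ for all $v\in \R^m$. Averaging $\omega_0$ with the uniform measure, we get a probability measure $\omega$ of full support, depending only on $x$, such that
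\begin{equation}\label{eq:pietsch}
\forall\, \Omega\subseteq\{1,\ldots,m\},\qquad \|\lambda\1_\Omega\|_E\le 2K\Delta\,\omega(\Omega)^{1/q}.
\end{equation}
From now on we consider only indices with $\xi_i>0$ and $\lambda_j>0$. Put $\zeta_j=\omega(j)/\lambda_j$, $\kappa_i=\lfloor\log_R\xi_i\rfloor$ and $\kappa'_j=\lfloor\log_R\zeta_j\rfloor$. By definition,
\begin{equation}\label{eq:expand}
H_{p,s}(x)=\sum_{i,j}\xi_i\,g_{l(i)}(\lambda_j)\langle \varphi_i,\psi_j\rangle.
\end{equation}

The terms of~\eqref{eq:expand} with $|\kappa_i-\kappa_j'|\le 1$ add up to $\langle A_{p,s},B_s(x)\rangle$, where
$$
A_{p,s}=\bigg(\sqrt{\frac{t_l}{R^\kappa}}\sum_{\substack{i:\ l(i)=l\\ \kappa_i=\kappa}}\xi_i\varphi_i\bigg)_{l,\kappa\in \Z}\qquad\text{and}\qquad
B_s(x)=\bigg(\sqrt{\frac{R^\kappa}{t_l}}\sum_{j:\ |\kappa_j'-\kappa|\le 1}g_l(\lambda_j)\psi_j\bigg)_{l,\kappa\in \Z}.
$$
These vectors belong to the Hilbertian direct sum of copies of $(X,\langle\cdot,\cdot\rangle)$. The first does not depend on $x$, and the second does not depend on $p$. Using~\eqref{eq:g},
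$$
|A_{p,s}|^2\le R\sum_i\tau_i\xi_i\le R\Delta\qquad\text{and}\qquad |B_s(x)|^2\le 3R\sum_j\zeta_j\sum_l\frac{g_l(\lambda_j)^2}{t_l}\le 3RQ^{2N}\sum_j\zeta_j\lambda_j\le 3RQ^{2N}.
$$

In each remaining term of~\eqref{eq:expand}, either $\xi_i<\zeta_j/R$ or $\xi_i>R\zeta_j$. The absolute value of such a term is at most $\xi_i\lambda_j|\langle \varphi_i,\psi_j\rangle|$. In the lattice case, the matrix $(|\langle \varphi_i,\psi_j\rangle|)$ is the identity. In the matrix case, write $\varphi_i=u_iv_i^*$ and $\psi_j=u_j'v_j'^*$. Then $|\langle \varphi_i,\psi_j\rangle|\le (|\langle u_i,u_j'\rangle|^2+|\langle v_i,v_j'\rangle|^2)/2$, and the right hand side is a doubly stochastic matrix, hence an average of permutation matrices.

In both cases it therefore suffices to bound the sum of $\xi_j'\lambda_j$ over those $j$ for which $\xi_j'<\zeta_j/R$ or $\xi_j'>R\zeta_j$, for an arbitrary nonnegative unit vector $\xi'\in E^*$. Indices of the first kind contribute at most $\sum_j\zeta_j\lambda_j/R\le 1/R$. The set $\Omega$ of indices of the second kind satisfies
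$$
\omega(\Omega)=\sum_{j\in \Omega}\zeta_j\lambda_j\le \frac1R\sum_j\xi_j'\lambda_j\le \frac{\Delta}{R}.
$$
Its contribution is at most $\|\lambda\1_\Omega\|_E$, so~\eqref{eq:inner} follows from~\eqref{eq:pietsch}.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:classical}}
Fix $0<\delta\le 1/200$ and take
$$
N=\big\lceil (K/\delta)^q\big\rceil,\qquad Q=\Delta/\delta,\qquad R=\Delta(K\Delta/\delta)^q.
$$
Put $A_p=N^{-1/2}(A_{p,s})_{s=0}^{N-1}$, $B(x)=N^{-1/2}(B_s(x))_{s=0}^{N-1}$ and $h_p(x)=\langle A_p,B(x)\rangle$.

Let $x,y\in \cM$ be distinct and write $z=x-y$, so that $1\le \|z\|\le \Delta$. Since the sets $W_s$ are disjoint, \eqref{eq:concave} gives
$$
\frac1N\sum_{s=0}^{N-1}\|z_{W_s}\|\le KN^{-1/q}\|z\|\le \delta\|z\|.
$$
The average over $s$ of the right hand side of~\eqref{eq:bands} is thus at most $80\delta\|z\|$. The right hand side of~\eqref{eq:inner} is at most $3\delta\le 3\delta\|z\|$. By Lemmas~\ref{lem:bands} and~\ref{lem:inner},
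$$
\forall\, p,e\in \cP,\qquad |\nabla h_p(e)|\le 1+86\delta\qquad\text{and}\qquad \nabla h_p(p)\ge 1-86\delta.
$$
So, the functions $h_p/(1-86\delta)$ define an element of $\cK_D$ for $D=(1+86\delta)/(1-86\delta)$. We have $\nabla h_p(e)=\langle A_p,\nabla B(e)\rangle$ and $|\nabla B(e)|\le 2\max_x|B(x)|$, whence
$$
\Gamma_D(\cM)\lesssim RQ^N\sqrt\Delta.
$$
Since $\Delta\ge 2$, the right hand side is at most a power of $\Delta$ that depends only on $q,K,\delta$. Taking $\delta$ to be a small multiple of $\min\{\e,1\}$ and applying Lemma~\ref{lem:gamma} proves~\eqref{eq:classical}. \qed

\section{Further discussion and open problems}\label{sec:discussion}

Theorem~\ref{thm:main} cannot distinguish between dimensions below $\log n$, as Remark~\ref{rem:log} shows. In particular, it does not solve the bi-Lipschitz embedding problem into $\R^k$ for infinite spaces. Our argument also relies on the freedom to choose the target norm. It therefore does not narrow the gap between the known bounds for embeddings of subsets of $\ell_1$ into $\ell_1^k$.

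Some structural assumption on $X$ beyond finite cotype is needed in Theorem~\ref{thm:classical}. It was recently shown~\cite{Uni26} that transportation cost spaces over snowflaked metric spaces satisfy uniform cotype estimates. Hence, for some $0<\theta<1$, a space of finite cotype contains the $\theta$-snowflakes of a sequence of expanders. These have aspect ratio $O((\log n)^\theta)$ and are $O((\log n)^{1-\theta})$-equivalent to the expanders themselves. By~\cite{Nao17} they require dimension $\exp(\Omega((\log n)^\theta))$, which violates~\eqref{eq:classical}.

Theorem~\ref{thm:classical} gives dimension $n^{o(1)}$ whenever the aspect ratio is $n^{o(1)}$, but it gives nothing once the aspect ratio is a large enough power of $n$. It does not decide the conjecture of~\cite[Section~4]{Nao17} on arbitrary finite subsets of $\ell_1$, and we were unable to answer the following question.

\begin{question}
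Does every $n$-point subset of the nuclear norm, or of a fixed Banach lattice of finite cotype, embed with distortion $O(1)$ into some normed space of dimension $n^{o(1)}$?
\end{question}

By Theorem~\ref{thm:main}, a negative answer is equivalent to the existence, for each $D>1$, of arbitrarily large subsets that carry $D$-certificates of polynomially small norm. By Theorem~\ref{thm:classical}, such subsets would have to have polynomially large aspect ratio.

\end{document}
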